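\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator*{\EE}{\mathbf{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sing}{Sing}
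\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Lower bounds for cubic hypersurfaces]{The optimal lower bound for cubic hypersurfaces in ten or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cubic hypersurface $X\subset\PP^{n-1}_\QQ$ with $n\geq10$ which is not a cone has $\gg B^{n-3}$ rational points of height at most $B$. Both the exponent and the range of $n$ are best possible. Kumaraswamy and Rome had obtained $\gg B^{n-9}$ points for $n\geq39$. Outside three explicit families of cubic forms we prove a localised asymptotic formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C\in\ZZ[x_1,\ldots,x_n]$ be a non-zero cubic form, defining a hypersurface $X\subset\PP^{n-1}_\QQ$. When $n\geq10$ there are points on $X$ over every completion of $\QQ$, by Demyanov~\cite{Dem} and Lewis~\cite{Lew}. A rational point was shown to exist by Davenport~\cite{Dav} for $n\geq16$, and by Heath-Brown for $n\geq14$~\cite{HB07} and for non-singular $X$ with $n\geq10$~\cite{HB83}. Bonolis, Browning, Glas and Wang~\cite{BBGW} have recently settled the whole range $n\geq10$. We are concerned with the number $N(X,B)$ of rational points on $X$ of naive height at most $B$.

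The expected order of magnitude is $B^{n-3}$, and a lower bound of this strength is known under various restrictions on $X$. Hooley~\cite{Hoo88} treated locally soluble non-singular hypersurfaces with $n\geq9$, and the work of Vaughan~\cite{Vau} gives an asymptotic formula for diagonal forms with $n\geq8$. For singular hypersurfaces the usual hypothesis involves the $h$-invariant, the least codimension of a rational linear subspace on which $C$ vanishes. Davenport and Lewis~\cite{DL} obtained an asymptotic formula when $h\geq17$, and the method of~\cite{HB07} allows $h\geq14$ (see~\cite[Theorem 1.2]{KR}).

Some restriction is needed. There are cubic forms in nine variables with no non-trivial rational zero, and such a form, regarded as a form in $n$ variables, has only $O(B^{n-9})$ integer zeros of size at most $B$. Wooley~\cite{Woo} predicted that this is the worst case.

\begin{conjecture}[Wooley]\label{conj}
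A cubic form in $n\geq10$ variables has $\gg B^{n-9}$ integer zeros in $[-B,B]^n$.
\end{conjecture}

Kumaraswamy and Rome~\cite{KR} proved that $N(X,B)\gg B^{n-9}$ if $X$ is not a cone and $n\geq39$. Excluding one further family, they reached $B^{n-7-\delta}$ for $n\gg\delta^{-1}$. The circle method is applied in~\cite{BBGW} under the assumption $X(\QQ)=\emptyset$, in order to reach a contradiction, and the problem of lower bounds is left open there. We show that cones are the only obstacle to the expected bound.

\begin{theorem}\label{main}
Let $X\subset\PP^{n-1}_\QQ$ be a cubic hypersurface which is not a cone, and let $n\geq10$. Then
$$N(X,B)\gg_X B^{n-3}$$
for all sufficiently large $B$.
\end{theorem}

The nonary forms just mentioned show that the theorem fails for $n=9$. Diagonal forms show that the exponent cannot be increased for any $n\geq10$. Since every $n\geq10$ is covered, we can also deal with cones.

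\begin{corollary}\label{cor}
We have $N(X,B)\gg_XB^{n-3}$ for large $B$, unless $C$ is a polynomial in nine rational linear forms. In particular, Conjecture~\ref{conj} is true.
\end{corollary}

\begin{proof}
Write $C$ as a non-degenerate form in $n'$ variables. If $n'\geq10$, apply Theorem~\ref{main} and let the other $n-n'$ variables run freely. If $n'\leq9$, then $C$ vanishes on a rational subspace of dimension $n-9$.
\end{proof}

We stated the conjecture for integer zeros because a cone in $\PP^9$ may have only one rational point. For $n\geq11$ the same proof gives $N(X,B)\gg B^{n-9}$ for all $X$.

For most forms we prove an asymptotic formula, Theorem~\ref{thmA} below. It answers a question raised in~\cite{BBGW}; see Remark~\ref{good}.

\subsection*{Notation}
We write $Z\subset\AA^n$ for the affine cone $C=0$, and $\sing Z$ for the locus $\nabla C=0$. Dimensions are affine dimensions unless we say otherwise. From now on a \emph{cone} in $\AA^n$ is any subvariety stable under scaling. The symmetric trilinear form attached to $C$ is $C(x,y,z)$, the Hessian matrix is $H(x)$, and $\partial_wC$ is the derivative in the direction $w$. Thus $X$ is non-conical, or $C$ is non-degenerate, precisely when $w\mapsto\partial_wC$ is injective. Vectors $c$ in the dual space are identified with linear forms. The symbol $\EE$ denotes an average, and $e_q(x)=e(x/q)=e^{2\pi ix/q}$. Implied constants may depend on $C$ and on $\ve>0$, whose value may change from line to line.

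\section{Overview of the proof}

For the rest of the paper $C$ is non-degenerate and $n\geq10$. We separate three families of forms from the others.

\begin{definition}
The form $C$ is \emph{special} if an invertible rational linear substitution brings it to one of the shapes
\begin{enumerate}[(I)]
\item $x_1Q_1(x)+x_2Q_2(x)+x_3Q_3(x)$,
\item $\sum_{i=5}^nx_iQ_i(x_1,\ldots,x_4)+R(x_1,\ldots,x_4)$,
\item $x_1Q(x)+R(x_2,\ldots,x_6)$,
\end{enumerate}
with quadratic forms $Q,Q_i$ and a cubic form $R$.
\end{definition}

\begin{theorem}\label{thmA}
Suppose that $C$ is not special. Then there exist an integer $M>1$, a set $\Omega$ of primitive vectors modulo $M$ stable under multiplication by units, a smooth compactly supported function $w\geq0$ on $\RR^n$, and a constant $\sigma>0$, such that
$$N_w(B):=\sum_{\substack{x\in\ZZ^n,\ C(x)=0\\ x\bmod M\in\Omega}}w(x/B)\sim\sigma B^{n-3}\qquad(B\to\infty).$$
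\end{theorem}

\begin{theorem}\label{thmB}
If $C$ is special, then $N(X,B)\gg B^{n-3}$ for large $B$.
\end{theorem}

These imply Theorem~\ref{main}. Indeed, in the situation of Theorem~\ref{thmA} the primitive vectors contribute
$$\sum_{(d,M)=1}\mu(d)N_w(B/d)\sim\sigma B^{n-3}\prod_{p\nmid M}(1-p^{3-n}).$$

\begin{remark}\label{good}
A form is \emph{good} in the sense of Davenport if, for each $r$, only $O(B^{r+\ve})$ integer vectors $|x|\leq B$ have $\rank H(x)=r$. It is asked in~\cite[\S1]{BBGW} whether goodness suffices for an asymptotic formula when $n\geq10$. No special form is good. In case (I) the Hessian has rank at most $6$ on a subspace of dimension $n-3$, in case (II) it has rank at most $8$ everywhere, and in case (III) it has rank at most $7$ on a hyperplane. So Theorem~\ref{thmA} gives a localised asymptotic formula for every good form.
\end{remark}

\subsection{The circle method}
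Poisson summation leads to the sums
$$S_q(c)=\sumstar_{a\bmod q}\ \EE_{x\bmod q}e_q(aC(x)+c\cdot x).$$
Theorem~\ref{thmA} reduces to showing that the sum of $|S_q(c)|$, over $q\asymp K$ and over $c\neq0$ in a cube of side $K^{1/3}$, is $O(K^{-\eta})$ for some $\eta>0$. Suppose that $S_p(c)\ll p^{-\mu/2}$ on a cone $V$ which has $O(L^\alpha)$ integer points in any cube of side $L$. Then $V$ should contribute $K^{1-\mu/2+\alpha/3}$, so we need
\begin{equation}\label{goal}
3\mu-2\alpha>6
\end{equation}
for every $V\neq\{0\}$.

This plan is that of~\cite{BBGW}. The stratified geometric sieve, the use of second moments and singular support, the treatment of a cube-full modulus at the scale of its cube root, and localisation at the bad primes all appear there. So does the use of Kempf's theory of instability~\cite{Kem}. What has to be replaced is the hypothesis $X(\QQ)=\emptyset$, and we do not use any result of~\cite{BBGW}.

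In Section~\ref{secgeom} we show that a form which is not special has singular locus of codimension at least $5$ and dual cone of dimension at least $7$. The rest of the geometry follows from these facts and the factoriality of $Z$. In Section~\ref{secprime} we gain a factor $p^{1/2}$ over Parseval's identity on every cone which does not contain the dual cone, and we gain more on cones of small span. Prime powers are treated in Section~\ref{secpower}. These estimates are combined in Section~\ref{seccount}, where two borderline cases of~\eqref{goal} require Salberger's work on surfaces. Theorem~\ref{thmA} follows in Section~\ref{secA}.

\subsection{The fibration method}
Theorem~\ref{thmB} is proved in Section~\ref{secB}. In case (I) a linear subspace already supplies enough points. In the other cases we fix some of the variables and solve a linear or quadratic equation in the rest, as do Watson~\cite{Wat} and Kumaraswamy and Rome~\cite{KR}. Case (II) is close to their treatment of forms which are linear in five variables. To avoid any loss we take the fixed variables to have size comparable to $B$.

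\section{Preliminaries}\label{secgeom}

In Sections~\ref{secgeom}--\ref{secA} we assume that $C$ is not special. In this section we work over $\Qb$. The conclusions concern constructible sets in families defined over $\ZZ$, so they remain true over $\overline{\FF}_p$, with uniform bounds on all degrees, when $p$ is large.

\subsection{Linear subspaces}

\begin{lemma}\label{TK}
If $T,K$ are linear subspaces with $C(T,K,K)=0$, then $\codim T+\codim K\geq5$.
\end{lemma}

\begin{proof}
We use Kempf's convexity argument~\cite{Kem}. Consider coordinates $x_i$ with real weights $w_i\geq0$ such that $\sum w_i\leq2$ and every monomial of $C$ has weight at least $1$. These conditions depend only on the filtration which the weights define on the space of linear forms. If the lemma fails, such a filtration exists: take a basis $(e_i)$ adapted to both $T$ and $K$, and put $w_i=\frac12(1_{e_i\notin T}+1_{e_i\notin K})$.

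Among these filtrations, one minimises $\sum w_i^2$, because there are only finitely many possible sets of monomials. It is unique, since two filtrations have a common adapted basis, in which we may average the weights. It is therefore Galois stable, and we may take the $x_i$ to be rational, with $w_1\geq\cdots\geq w_n$.

Excluding the shapes (I) and (II) gives $3w_4\geq1$ and $w_1+2w_5\geq1$. Excluding (III) shows that $C|_{x_1=0}$ is not of the form $x_2^2\ell(x)+R(x_2,\ldots,x_5)$, whence $w_2+w_3+w_6\geq1$. Therefore
$$2\geq(w_1+w_5)+(w_2+w_3+w_6)+w_4\geq\tfrac12(1+w_1)+\tfrac43\geq2.$$
It follows that $w_1=1/3$ and $w_n=0$. Then $x_n$ does not occur in $C$, a contradiction.
\end{proof}

Taking $T=K$, we see that $Z$ contains no subspace of codimension $2$. Thus $C$ is irreducible, and so is its restriction to any hyperplane.

\begin{lemma}\label{three}
The restriction of $C$ to a hyperplane is never a polynomial in three linear forms.
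\end{lemma}

\begin{proof}
Such a hyperplane $z=0$ is not rational, since (III) is excluded. We have $z\mid\partial_wC$ for all $w$ in a subspace $W$ of codimension $4$. Let $(z',W')$ be a Galois conjugate with $z'$ not proportional to $z$. Then $\partial_wC$ is a multiple of $zz'$ for all $w\in W\cap W'$. This is impossible, as $\dim W\cap W'\geq2$.
\end{proof}

\subsection{The dual variety and the singular locus}
Let $Z^*$ be the closure of $\nabla C(Z)$. It spans the dual space, because no $\partial_wC$ with $w\neq0$ vanishes on $Z$. Let $c\in Z^*$ be general. By biduality, the closure of $\{x\in Z:\nabla C(x)\in\Qb^*c\}$ is the linear space $N_c=(T_cZ^*)^\perp\subset c^\perp$. Hence there is a non-zero quadratic form $Q$ on $N_c$ such that
\begin{equation}\label{gauss}
C(u,u,\cdot)=Q(u)c\qquad(u\in N_c).
\end{equation}
We will differentiate this identity to obtain a Clifford module. Such modules are familiar from the study of degenerate secant varieties~\cite{Lan}. We also use the standard fact that a linear space of quadratic forms of rank at most $2$ either has a common linear factor or lies in $\Sym^2A$ for a two-dimensional space $A$ of linear forms.

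\begin{lemma}\label{cliff}
Suppose that $\dim Z^*\leq6$. Then $\dim Z^*=6$ and $n=10$. Moreover, for general $c\in Z^*$ the set $K_c=N_c\cap\sing Z$ is a subspace of dimension $3$, and the forms $\partial_wC|_{c^\perp}$ with $w\in K_c$ make up a space $\Sym^2A$ with $\dim A=2$.
\end{lemma}

\begin{proof}
Put $E=c^\perp/N_c$ and $e=\dim E=\dim Z^*-1$, so that $1\leq e\leq5$ and $E^*=T_cZ^*/\langle c\rangle$. For $u\in N_c$ the form $C(u,\cdot,\cdot)$ induces a symmetric map $H_u:E\to E^*$. Move $c$ in the direction $\xi\in T_cZ^*$, and let $\dot u$ be the corresponding derivative of $u\in N_c$. It lies in $c^\perp$, and modulo $N_c$ it is bilinear in $u$ and $\xi$ and vanishes for $\xi=c$. Define $A_u:E^*\to E$ by $A_u\xi=2\dot u$. Differentiating~\eqref{gauss} gives
\begin{equation}\label{HA}
H_uA_u=Q(u)\,\mathrm{id}.
\end{equation}

We claim that $u\mapsto H_u$ is injective. If $u\neq0$ and $H_u=0$, then $Q(u)=0$, so that $u\in\sing Z$. Also $\partial_uC=c\ell$ for a linear form $\ell\neq0$. Suppose that this happens for general $c$, and take two general members $(c,u,\ell)$, $(c',u',\ell')$ of an irreducible family of such triples dominating $Z^*$. Then $c(u')c'(u)\neq0$, because $Z^*$ spans. Since $u$ and $u'$ are singular, $c(u')\ell(u')=c'(u)\ell'(u)=0$. Hence $\ell(u')=\ell'(u)=0$ and
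$$c(u')\ell=\partial_u\partial_{u'}C=c'(u)\ell'.$$
So $\ell$ is constant up to scalars. The products $c\ell$ then span the $n$-dimensional space of all derivatives of $C$, and $\ell\mid C$. This contradiction proves the claim.

Fix $x\in N_c$ with $Q(x)=1$, and use $H_x$ to make $E$ a non-degenerate quadratic space. Let $K$ be the orthogonal complement of $x$ for $Q$. For $u\in K$ the map $J_u=H_x^{-1}H_u$ is self-adjoint, and~\eqref{HA} at $x+tu$ gives $J_u^2=-Q(u)$. These maps form a space $\mathcal J$ which does not contain the identity, and $\dim\mathcal J=n-e-2\geq8-e$.

Suppose that $J^2=1$ for some $J\in\mathcal J$. Its eigenspaces $E_\pm$ are non-zero, and we may assume that $\dim E_+\leq\dim E_-$. The elements of $\mathcal J$ which anticommute with $J$ correspond to maps $\phi:E_+\to E_-$ for which $\phi^*\phi$ and $\phi\phi^*$ are the same scalar. They form a space of dimension $f\geq7-e$. There are three cases.
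\begin{itemize}
\item If $\dim E_+=1$, then $\phi=0$ unless $\dim E_-=1$. So $f\leq1$.
\item If the dimensions are $(2,2)$, then $\phi$ is diagonal or antidiagonal in hyperbolic bases. So $f\leq2$.
\item If they are $(2,3)$, then the scalar is zero and $\phi$ is a tensor product of two isotropic vectors. Neither space contains an isotropic plane, so $f\leq1$.
\end{itemize}
Each case contradicts $f\geq7-e$.

Thus $Q|_K=0$, so that $K=K_c$. Every element of $\mathcal J$ has isotropic image, and hence rank at most $2$. If the corresponding quadratic forms had a common factor, the cofactors would form an isotropic space, giving $\dim\mathcal J\leq2$. So they lie in some $\Sym^2A$, and $8-e\leq n-e-2\leq3$. The lemma follows.
\end{proof}

\begin{proposition}\label{singdual}
We have $\dim\sing Z\leq n-5$ and $\dim Z^*\geq7$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a component of $\sing Z$ of dimension at least $n-4$. Let $L$ be its span and $S$ the closure of $\Phi+\Phi$. Then $S\subset Z$.

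Suppose that $S=Z$. For general $x\in Z$, the set of $y\in\Phi$ with $x-y\in\Phi$ has dimension at least $n-7$. Such $y$ satisfy $\nabla C(ay+b(x-y))=ab\nabla C(x)$, so they lie in $N_c$ for $c=\nabla C(x)$. They obey the two independent conditions $Q(y)=0$ and $2Q(x,y)=Q(x)\neq0$. Hence $\dim N_c\geq n-5$, contrary to Lemma~\ref{cliff}. So $\dim S\leq n-2$.

Suppose that $S=L$. Then $\codim L$ is $3$ or $4$. If $\Phi=L$ we contradict Lemma~\ref{TK} with $K=L$ and $T=\AA^n$. Otherwise $\codim L=3$ and $\Phi$ is a non-linear hypersurface in $L$. The derivatives of $C$ then restrict on $L$ to multiples of a single quadratic form. We contradict Lemma~\ref{TK} with $K=L$ and $T$ a hyperplane.

So $S$ is not linear. We recall a theorem of Scorza and Edwards~\cite[\S\S1.2, 3.4]{Rus}: if the secant variety of an irreducible projective variety of dimension $k$ is not linear, then it has dimension at least $k+2$, with equality only for cones over a curve or over the Veronese surface. It follows that $\dim S=n-2$, that $\codim L\leq1$, and that $\Phi$ is invariant under translation by a subspace $W$ of dimension at least $n-7$. For $w\in W$ and $y\in\Phi$ we have $C(w,y,\cdot)=0$, so the radical of $\partial_wC$ contains $L$. This forces $\dim W\leq1$, and the first assertion is proved.

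Now suppose that $\dim Z^*=6$ and $n=10$. The pairs $(c,w)$ with $w\in K_c$ form an irreducible variety of dimension $9$, and $w$ lies in $\sing Z$, which has dimension at most $5$. So a general $w$ occurs with a four-dimensional set of $c$. But a quadratic form of rank at least $3$ has rank at most $2$ on $c^\perp$ only for a set of $c$ of dimension at most $3$. Hence the forms $\partial_wC$ with $w\in K_c$ themselves have rank at most $2$, and they make up a space $\Sym^2A_c$.

The space $K_c\subset c^\perp$ varies with $c$, so the planes $A_c$ sweep out a cone of dimension at least $3$. The squares of its elements span at least $6$ dimensions. If $\partial_wC=a^2$ and $\partial_{w'}C=a'^2$ with $a,a'$ independent, then $a(w')a=a'(w)a'$, so that $C(w,w',\cdot)=0$. We obtain a six-dimensional subspace of $\sing Z$, contrary to the first assertion.
\end{proof}

\subsection{Divisors and the Hessian}

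\begin{lemma}\label{div}
Let $\Sigma\subset Z$ be a closed irreducible cone of dimension $n-2$.
\begin{enumerate}[(i)]
\item Let $W$ be a subspace of the span of $\Sigma$, with $\dim W\geq2$, such that $\partial_wC$ vanishes on $\Sigma$ for all $w\in W$. Then $\Sigma=Z\cap\{z=0\}$, where $z$ is the unique common linear factor of these derivatives, and $C|_{z=0}$ is invariant under translation by $W$.
\item We have $\dim\nabla C(\Sigma)\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{singdual}, the hypersurface $Z$ is regular in codimension $3$. Its coordinate ring is therefore factorial, by Grothendieck's theorem~\cite[XI, 3.14]{SGA2}. So the ideal of $\Sigma$ is $(C,z)$ for some form $z$. In (i), this form divides two independent quadratic forms, so it is linear. The rest of (i) is immediate.

Suppose that (ii) fails. For general $c\in\nabla C(\Sigma)$, the closure of $\{x\in\Sigma:\nabla C(x)\in\Qb^*c\}$ is a cone in $c^\perp$ of dimension at least $n-4$. Its intersection with $\sing Z$ is cut out by one equation, so it contains a component of $\sing Z$ of dimension $n-5$. One component occurs for a dense set of $c$, and (i) applies to its span $W$. Thus
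$$C=zG+R(y_1,\ldots,y_4),$$
with $G$ quadratic, $R$ irreducible, and $z,y_i$ vanishing on $W$. On $\Sigma$ the gradient of $C$ is $(G,\nabla R,0)$. The linear forms $\partial_wG$, for $w\in W$, are not all multiples of $z$. So the image of $R=0$ under $\nabla R$ has dimension at most $2$. In other words, the cubic surface $R=0$ is developable. The tangent surface of a space curve has degree at least $4$, so this surface is a cone. That contradicts Lemma~\ref{three}.
\end{proof}

\begin{lemma}\label{hess}
At a general point of $Z$ we have $\rank H(x)\geq8$. For each $r$, the locus $\rank H(x)\leq r$ has codimension at least $7-r$ in $\AA^n$.
\end{lemma}

\begin{proof}
At a general $x\in Z$, the kernel of $H(x)$ lies in $T_xZ$, and the image of $T_xZ$ is a tangent space to $Z^*$. So the rank is $\dim Z^*+1$.

We have $\nabla C(x+y)-\nabla C(x-y)=2H(x)y$. If the second assertion fails, the fibre product of $\nabla C$ with itself therefore has a component of dimension at least $2n-6$. Let $\Sigma$ be the larger of the closures of its two projections, and put $d=\dim\nabla C(\Sigma)$. Then $\Sigma$ is an irreducible cone and $2\codim\Sigma+d\leq6$. The fibre over $0$ lies in $\sing Z$, so $\codim\Sigma+d\geq5$. The case $\Sigma=\AA^n$ is excluded by $\dim Z^*\geq7$. Hence $\Sigma$ is a hypersurface other than $Z$, and $d=4$.

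Every component of a fibre of $\nabla C|_\Sigma$ has dimension at least $n-5$. The function $C$ is constant on it, since Euler's identity gives $3\,dC=dC$ there. So $\Sigma\cap Z$ is a union of such components, and its image has dimension at most $3$. This contradicts Lemma~\ref{div}(ii).
\end{proof}

\subsection{Linear sections}

\begin{lemma}\label{slice}
Let $N$ be a proper subspace with $\dim N\geq2$.
\begin{enumerate}[(i)]
\item For general $y$, the polynomial $C|_{y+N}$ is irreducible.
\item The set of $y$ with $y+N\subset Z$ has codimension at least $3$, apart from at most one exceptional component. This has the form $Z\cap\{z=0\}$, where $z$ vanishes on $N$ and $C|_{z=0}$ is invariant under $N$. If $N$ is rational, we may take $z$ to be rational.
\item Let $\codim N=3$ and $N\not\subset Z$. Then $C|_{\langle y,N\rangle}$ is irreducible for all but finitely many $[y]\in\PP(\AA^n/N)$. For general $y$ it is not a polynomial in three linear forms.
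\end{enumerate}
\end{lemma}

\begin{proof}
(i) The polynomial $C(y+u)$ in $u\in N$ is non-constant, and it is irreducible over $\Qb(y)$. If it is not absolutely irreducible, it is a product of two or three conjugate linear factors. If two of the corresponding hyperplanes meet, generic smoothness shows that $\sing Z$ has codimension $2$. So they are parallel, and $C(y+u)$ is a polynomial in one linear form $\ell_y(u)$. Its leading form is $C(u)$ or $3C(y,u,u)$. A linear space of quadratic forms of rank at most $1$ has dimension at most $1$, so $\ell_y$ is constant up to scalars. Then $C$ is degenerate.

(ii) Apply Lemma~\ref{div}(i) with $W=N$. Rationality follows from uniqueness.

(iii) A reducible section contains a hyperplane of $\langle y,N\rangle$, which meets $N$ in a hyperplane $N_0$ of $N$ contained in $Z$. There are at most three such $N_0$. If one occurs for infinitely many $[y]$, then it has an exceptional component in the sense of (ii). This contradicts Lemma~\ref{three}.

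Suppose that the general section is invariant under translation by a subspace $W_y$ of dimension $n-5$. By Bertini's theorem $W_y\subset N\cup\sing Z$. If $W_y\subset N$, choose $w\in W_y$ varying with $y$, and differentiate $C(w,w,y)=0$. Since $\dot w\in N$ we have $C(w,\dot w,y)=0$, so $C(w,w,\dot y)=0$ for all $\dot y$. In either case, then, $W_y$ is a component of $\sing Z$, so it is independent of $y$. For $w\in W_y$ the form $\partial_wC$ now vanishes on every general $\langle y,N\rangle$, which is impossible.
\end{proof}

\section{Exponential sums to prime moduli}\label{secprime}

In this section $k$ is a finite field of large characteristic $p$, with $q$ elements and a non-trivial additive character $\psi$. Put
$$S(k;c)=\EE_{x\in k^n}(q1_Z(x)-1)\psi(c\cdot x),$$
so that $S(\FF_p;c)=S_p(c)$. Let $V$ be a closed cone of dimension $v$ in the dual space, defined and irreducible over $\QQ$. We say that $\mu$ is \emph{admissible} for $V$ if there is a dense open cone $U\subset V$ such that $S_p(c)\ll p^{-\mu/2}$ for all large $p$ and all $c\in U(\FF_p)$.

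For an absolutely irreducible cubic form $G$ in $m$ variables over $k$, write $\epsilon(G)=q^{1-m}\#\{G=0\}-1$. We use three known estimates. The Lang--Weil bound gives $\epsilon(G)\ll q^{-1/2}$. Browning~\cite{Bro} gives $\epsilon(G)\ll q^{-1}$ if $G$ is not a polynomial in three linear forms. Hooley~\cite{Hoo91} gives $\epsilon(G)\ll q^{1-s/2}$ if the singular locus has codimension $s$ in $\AA^m$. By homogeneity,
\begin{equation}\label{section}
S(k;c)=\frac{\epsilon(C|_{c^\perp})-\epsilon(C)}{q-1}\quad(c\neq0),\qquad S(k;0)=\epsilon(C).
\end{equation}
Lemma~\ref{three} and Proposition~\ref{singdual} therefore give the following.

\begin{lemma}\label{point}
We have $S_p(0)\ll p^{-3/2}$, and $S_p(c)\ll p^{-2}$ for $c\not\equiv0\bmod p$.
\end{lemma}

The next lemma is a form of Hooley's method of moments.

\begin{lemma}\label{moment}
Let $V\neq\{0\}$. Suppose that for each large $p$ there is a dense open set $U'\subset V_{\FF_p}$ such that
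$$\sum_{c\in U'(k)}|S(k;c)|^2\ll_pq^{v-\mu}$$
for all finite extensions $k/\FF_p$. Then $\mu$ is admissible for $V$.
\end{lemma}

\begin{proof}
For $c\neq0$ we have $q^{n-1}S(k;c)=1+q\#(X\cap c^\perp)(k)-\#X(k)$. The cohomology of the universal hyperplane section thus expresses $S(k;c)$ as the trace function of a virtual constructible $\Qb_\ell$-sheaf on the dual projective space over $\ZZ[1/\ell]$. Choose a smooth dense open cone $U\subset V\setminus\{0\}$ over which the sheaves involved are lisse, after inverting finitely many primes.

Let $U_0$ be a connected component of $U_{\FF_p}$ with a rational point, so that $U_0$ is geometrically connected. Write the virtual sheaf on $U_0$ as $\sum m_i\mathcal F_i$, with distinct irreducible lisse sheaves $\mathcal F_i$ and $m_i\neq0$. Here $\sum|m_i|\rank\mathcal F_i=O(1)$ uniformly in $p$. By Deligne~\cite{Del}, each $\mathcal F_i$ is pure of some integer weight $w_i$. Let $w$ be the largest weight. By the trace formula and Deligne's bound, the quantity
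$$q^{-v-w}\sum_{c\in(U_0\cap U')(k)}|S(k;c)|^2$$
differs by $O_p(q^{-1/2})$ from the trace of Frobenius on the geometric coinvariants of $\sum_{w_i=w_j=w}m_im_j\mathcal F_i\otimes\mathcal F_j^\vee$. The eigenvalues have modulus $1$. By Schur's lemma, the mean value of this trace over the degrees $[k:\FF_p]$ is $\sum_{w_i=w}m_i^2>0$. Hence $w\leq-\mu$, as required.
\end{proof}

\begin{lemma}\label{perverse}
The exponent $v-1$ is admissible for $V$. If $Z^*\not\subset V$, then $v$ is admissible.
\end{lemma}

\begin{proof}
Parseval's identity gives $\sum_c|S(k;c)|^2\ll q$, which proves the first assertion.

For the second we work over $\FF_p$, using perverse sheaves and weights~\cite{BBD}. The Fourier transform $\mathrm{FT}$ is an exact equivalence on perverse sheaves on $\AA^n$, and it raises weights by $n$~\cite{KL}. Since $Z$ is a hypersurface, $\Qb_{\ell,Z}[n-1]$ is perverse, of weights at most $n-1$. It has no non-zero perverse quotient with smaller support. So there is an exact sequence
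$$0\to\mathcal K\to\Qb_{\ell,Z}[n-1]\to\mathcal P\to0,$$
where $\mathcal P$ is the intersection complex of $Z$ and $\mathcal K$ has weights at most $n-2$. The sheaf $\mathrm{FT}(\mathcal P)$ is geometrically simple and pure of weight $2n-1$. Let $Y$ be its support.

We claim that $Z^*\subset Y$. Let $\mathcal F$ be the intersection complex of $X$. Let $b$ be the blow-up of the origin in $\AA^n$, and $\pi$ its projection to $\PP^{n-1}$. The complexes $b_!\pi^*\mathcal F[1]$ and $\mathcal P$ agree away from the origin, so their Fourier transforms differ by geometrically constant complexes. Integrating along the fibres of $\pi$ shows that, away from the origin, $\mathrm{FT}(b_!\pi^*\mathcal F)$ is the pull-back of the Radon transform of $\mathcal F$, up to shift and twist. So the Radon transform is lisse near $[c]$ for every non-zero $c\notin Y$. On the other hand, the projectivised singular supports of a sheaf and its Radon transform correspond under the Legendre transform (Beilinson~\cite[Lemma 3.3]{Bei}; see~\cite{Bar} for $\ell$-adic coefficients). The singular support of $\mathcal F$ contains the conormal bundle of the smooth locus of $X$. So the Radon transform is not lisse near any point of the dual variety. This proves the claim.

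Let $V_0$ be a geometric component of $V_{\FF_p}$. For large $p$ it does not contain $Z^*$, so $V_0\neq Y$. On a dense open subset of $V_0$, the stalks of $\mathrm{FT}(\mathcal K)$ lie in degrees at most $-v$. By simplicity, those of $\mathrm{FT}(\mathcal P)$ lie in degrees at most $-v-1$. All these stalks have weights at most $2n-2-v$. Hence $q^{n-1}S(k;c)\ll_pq^{n-1-v/2}$ on this subset, and Lemma~\ref{moment} applies.
\end{proof}

We call $V$ a \emph{scroll} if it is the union of a one-parameter family of linear subspaces of dimension $v-1$.

\begin{lemma}\label{span}
Let $V\neq\{0\}$ be geometrically irreducible, with $V(\QQ)$ Zariski dense, and let $\Pi$ be its span.
\begin{enumerate}[(i)]
\item If $\dim\Pi\leq6$, then $v+1$ is admissible.
\item If $V$ is linear and $v=3$, then $5$ is admissible.
\item If $v=4$, and either $V$ is a scroll or $\dim\Pi=7$, then $5$ is admissible.
\end{enumerate}
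\end{lemma}

\begin{proof}
In each case we check the hypothesis of Lemma~\ref{moment}. For a subspace $N\subset k^n$ put $\Delta(y)=q^{1-\dim N}\#(Z\cap(y+N))-1$. The restriction of $S(k;\cdot)$ to $N^\perp$ is the Fourier transform of $\Delta$ on $k^n/N$, so
\begin{equation}\label{pars}
\sum_{c\in N^\perp}|S(k;c)|^2=\EE_y\Delta(y)^2.
\end{equation}
We have $\Delta(y)=q-1$ if $y+N\subset Z$, and $\Delta(y)\ll1$ otherwise.

Let $\dim\Pi\leq7$ and $N=\Pi^\perp$. By Lemma~\ref{slice}(i), $\Delta(y)\ll q^{-1/2}$ off a hypersurface. Let $\Sigma$ be the exceptional component in Lemma~\ref{slice}(ii), or the empty set if there is none. Then
\begin{equation}\label{exc}
\EE_y\big(\Delta(y)-q1_\Sigma(y)\big)^2\ll q^{-1}.
\end{equation}
If $\dim\Pi\leq6$, then $\Sigma$ is empty because (III) is excluded. This proves (i).

Next let $N$ be any subspace of codimension $3$ which is not contained in $Z$. For $y\notin N$ we have $\Delta(y)=\epsilon(C|_{\langle y,N\rangle})+O(q^{-1})$. By Lemma~\ref{slice}(iii), this is $O(q^{-1})$ off a surface in $k^n/N$, and $O(q^{-1/2})$ off $O(1)$ lines. So~\eqref{pars} is $O(q^{-2})$, uniformly in $N$. Since (I) is excluded, this proves (ii).

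In (iii) we may assume that $\dim\Pi\geq7$, so that $\deg V\geq4$. Suppose that $V$ is a scroll. Planes and quadrics are the only doubly ruled surfaces, so a general point of $V$ lies on just one three-dimensional subspace of $V$. The one through a general rational point is rational, and its annihilator is therefore not contained in $Z$. So the same is true of a general member of the family. The $k$-points of a dense open subset of $V$ lie on $O(q)$ such members, and the second moment is $O(q^{-1})$.

Finally, let $\dim\Pi=7$ and suppose that $V$ is not a scroll. By~\eqref{exc} we may assume that $\Sigma\neq\emptyset$. Then $C=zG+R(y_1,\ldots,y_6)$, where $z,y_1,\ldots,y_6$ is a basis of $\Pi$. The irreducible cubic $\Sigma$ contains at most a one-parameter family of linear divisors. As $V$ is not a scroll, a general $c=(c_0,c')\in V$ annihilates none of them. So $c'\neq0$ and $R|_{c'^\perp}$ is irreducible. The identity~\eqref{section} for $R$ now shows that the Fourier transform of $q1_\Sigma$ at $c$ is $O(q^{-5/2})$. Together with~\eqref{exc}, this gives a second moment $O(q^{-1})$.
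\end{proof}

\section{Exponential sums to prime power moduli}\label{secpower}

\subsection{Squares}

\begin{lemma}\label{square}
The dual space has a partition into finitely many locally closed cones $U$, defined over $\QQ$, such that
$$S_{p^2}(c)\ll p^{-(2\dim U+4)/3}$$
whenever $p$ is large and $c\bmod p\in U(\FF_p)$.
\end{lemma}

\begin{proof}
Shifting $a$ and $x$ by multiples of $p$ gives
$$|S_{p^2}(c)|\leq p^{1-n}\#\{(a,x)\in\FF_p^*\times Z(\FF_p):a\nabla C(x)=-c\}.$$
Choose the partition so that the fibres of $(a,x)\mapsto-a\nabla C(x)$ over each $U$ are empty or have constant dimension $f$. In the second case put $d=\dim U$. A component of dimension $d+f$ of the preimage of $U$ has closure $\mathbf G_m\times\Sigma$, for a cone $\Sigma\subset Z$ with $\dim\nabla C(\Sigma)=d$. The codimension of $\Sigma$ in $Z$ is $\delta=n-d-f$, and our bound is $O(p^{1-d-\delta})$. So we need $d+3\delta\geq7$. This follows from Proposition~\ref{singdual} if $\delta=0$ or $2$, and from Lemma~\ref{div}(ii) if $\delta=1$. It is trivial if $\delta\geq3$.
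\end{proof}

\subsection{Higher powers}
Write $k=3j+s$ with $s\in\{0,1,2\}$. A \emph{cell} for $p^k$ is a coset $\Gamma$ of a lattice $\Lambda$ with $p^{j+1}\ZZ^n\subset\Lambda\subset p^j\ZZ^n$. If $[\Lambda:p^{j+1}\ZZ^n]=p^r$, we put $\|\Gamma\|=p^{sr/3}$. Up to a constant, this bounds the number of points of $\Gamma$ in a cube of side $p^{k/3}$. A function $f$ on $\ZZ^n$ has \emph{cost} at most $\kappa$ if there are finitely many cells $\Gamma$ and numbers $\lambda_\Gamma\geq0$ with
$$|f|\leq\sum\lambda_\Gamma1_\Gamma,\qquad\sum\lambda_\Gamma\|\Gamma\|\leq\kappa.$$
In particular $|f(0)|\leq\kappa$.

Let $r_e(x)$ be the number of elementary divisors of $H(x)$ which are not divisible by $p^e$. It depends only on $x$ modulo $p^e$.

\begin{lemma}\label{phase}
Let $p>3$, $j\geq1$, $p\nmid a$ and $x\in\ZZ^n$. Then the function
$$G(c)=\EE_ue_{p^k}\big(aC(x+p^ju)+c\cdot(x+p^ju)\big)$$
has cost at most $p^{-(r_1+\cdots+r_j)/2-sr_1/6}$, where $r_e=r_e(x)$.
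\end{lemma}

\begin{proof}
Put $b=(c+a\nabla C(x))/p^j$ and $H=H(x)$. Then $G(c)=0$ unless $b$ is integral, and in that case
$$|G(c)|=\Big|\EE_ue_{p^{j+s}}\big(b\cdot u+\tfrac a2u^tHu+ap^jC(u)\big)\Big|.$$
If $s\geq1$, shifting $u$ by multiples of $p^{j+s-1}$ shows that this vanishes unless $b\in H\ZZ^n+p\ZZ^n$. So for every $s$ the function $G$ is supported on one cell $\Gamma$, with $\|\Gamma\|=p^{sr_1/3}$.

Diagonalise $H=H'\oplus H''$ over $\ZZ_p$, with $H'$ invertible of order $r_1$ and $p\mid H''$. Write $u=(u',u'')$ accordingly, and translate $u'$ to remove $b'$. For each $u''$, Hensel's lemma gives a unique critical point $u'$ of the phase, and it is $p^j$ times a convergent power series in $u''$ over $\ZZ_p$. We evaluate the average over $u'$ by stationary phase. The Gauss sum which appears depends only on $aH'$ modulo $p$, so
$$|G(c)|=p^{-(j+s)r_1/2}\Big|\EE_{u''}e_{p^{j+s}}\big(b''\cdot u''+\tfrac a2u''^tH''u''+p^j\theta(u'')\big)\Big|,$$
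for another such power series $\theta$. Square the last average and introduce a difference $h$. Shifting $u''$ by multiples of $p^s$ shows that only those $h$ with $H''h\equiv0\bmod p^j$ contribute. They have density $\prod_{e\leq j}p^{r_1-r_e}$. Hence $|G(c)|\leq p^{-(r_1+\cdots+r_j)/2-sr_1/2}$.
\end{proof}

\begin{proposition}\label{cube}
If $p$ is large and $k\geq3$, then $S_{p^k}$ has cost at most $p^{-1-k/1000}$.
\end{proposition}

\begin{proof}
Let $\mathcal X_e$ be the set of classes modulo $p^e$ which contain a solution of $C(x)\equiv0\bmod p^{3e-1}$. The sum over $a$ vanishes unless $p^{k-1}\mid C(x)$, so only classes in $\mathcal X_j$ contribute to $S_{p^k}$. By Lemma~\ref{phase}, the cost is at most
\begin{equation}\label{tree}
p^{k-jn}\sum_{x\in\mathcal X_j}p^{-(3+s)r_1(x)/6}\prod_{e=1}^{j-1}p^{-r_{e+1}(x)/2}.
\end{equation}
We average over the $p$-adic digits of $x$ one at a time.

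The first digit lies in $Z(\FF_p)$. By Lemma~\ref{hess}, the digits with $r_1=r$ have density $O(p^{-1})$ if $r\geq8$, and $O(p^{-\max(2,7-r)})$ if $r\leq7$. The worst case is $r=5$. So the first digit contributes
$$O(p^{-9/2-5s/6})=O(p^{-4-s-1/6}).$$

Now let $e\geq1$, fix $x$ modulo $p^e$, and consider the lifts $x+p^eu$ with $u\in\FF_p^n$. We make two observations.

(a) Let $R$ be a fixed non-zero form of degree $D$. The $p$-part of the content of the polynomial $R(x+p^eu)$ divides $p^{De}$. Dividing by it and reducing gives a non-zero polynomial $\overline R$ over $\FF_p$. If the class of $x+p^eu$ modulo $p^{e+1}$ contains a zero of $R$ modulo $p^{De+1}$, then $\overline R(u)=0$. In particular, the lifts in $\mathcal X_{e+1}$ have density $O(p^{-1})$.

(b) Diagonalise $H(x)=H'\oplus p^eH''$, with $H'$ of order $r_e$, and let $K$ be the reduction of the second summand. Since $p^{e-1}H'^{-1}$ is integral, taking a Schur complement gives
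$$r_{e+1}(x+p^eu)=r_e(x)+\rank_{\FF_p}\big(H''+H(u)|_K\big).$$
At any geometric point of the locus $r_{e+1}=r$, the kernel $K'\subset K$ of the last matrix has codimension $r$ in $\AA^n$. As in Davenport's argument~\cite{Dav}, the tangent space $T$ of this determinantal locus satisfies $C(T,K',K')=0$. By Lemma~\ref{TK}, the lifts with $r_{e+1}=r$ have density $O(p^{r-5})$.

It follows that the lifts with $r_{e+1}=r$ contribute $O(p^{-r/2-\max(1,5-r)})$. This is $O(p^{-3})$ for $r=4$ and $O(p^{-7/2})$ for every other $r$. We show that the better bound is available for many $e$. Put $b=\lceil j/2\rceil$ and split~\eqref{tree} according to whether $r_b\geq5$ or $r_b\leq4$. In the first part, the better bound holds for all $e\geq b$.

For the second part, use Lemma~\ref{hess} to choose a minor $F$ of order $5$ of $H$ which is not divisible by $C$. Taking resultants, we find non-zero forms $R_1,\ldots,R_n$ in the ideal $(C,F)$, of degree at most $15$, such that $R_i$ does not involve $x_i$. If $x\in\mathcal X_j$ and $r_b(x)\leq4$, then $p^b\mid R_i(x)$ for all $i$. So for $15e<b$, observation (a) confines the digit $u$ to the common zeros of the $\overline R_i$. These polynomials have no common factor, since $\overline R_i$ does not involve $u_i$. So the density is $O(p^{-2})$, and the better bound holds for these $e$.

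In both parts the better bound holds for at least $\max(0,j/30-1)$ values of $e$. Hence there is a constant $A$ such that~\eqref{tree} is at most
$$A^jp^{-7/6-\max(0,\,j/60-1/2)}\leq p^{-1}(Ap^{-1/180})^j.$$
Since $j\geq k/5$, the proposition follows.
\end{proof}

\subsection{Small primes}
For every $p$ the form $C$ has a non-trivial zero over $\QQ_p$~\cite{Dem,Lew}. If this zero is singular, then $C$ is equivalent to $x_1Q+R$, with $Q\neq0$ and $R$ free of $x_1$. So there is always a non-singular zero, and the $p$-adic zeros are Zariski dense in $Z$. By Lemma~\ref{hess} we may choose a primitive non-singular zero $x_p\in\ZZ_p^n$ and an integer $m=m_p\geq1$ such that some minor of order $8$ of $H(x_p)$ is not divisible by $p^m$. Let $\Omega_p$ be the set of unit multiples of $x_p$ modulo $p^m$.

\begin{lemma}\label{bad}
For any prime $p$ and any $k\geq0$, the function
$$c\mapsto\sumstar_{a\bmod p^k}\ \EE_{x\bmod p^{k+m}}1_{\Omega_p}(x)e_{p^k}(aC(x))e_{p^{k+m}}(c\cdot x)$$
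has cost $O_p(p^{-k/3})$ with respect to the cells for $p^k$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Put $l=\lceil k/3\rceil$, fix $a$ and $x$ modulo $p^l$, and average over $x+p^lu$. This average vanishes unless $c\equiv-p^ma\nabla C(x)\bmod p^{l+m}$. It is then a quadratic Gauss sum modulo $p^{k-2l}$. The square of its absolute value is at most the density of the solutions to $H(x)h\equiv0\bmod p^{k-2l}$, which is $O_p(p^{-8(k-2l)})$. So the cost is $O_p(p^{k-4(k-2l)})$.
\end{proof}

\section{Averages of exponential sums}\label{seccount}

\subsection{Integer points on cones}
In this subsection $V\neq\{0\}$ is a closed geometrically irreducible cone of dimension $v$ and degree $d$, with $V(\QQ)$ Zariski dense. A \emph{slicing} of $V$ is a pair $(t,\beta)$ of one of the following kinds:
\begin{enumerate}[(A)]
\item $t=v$ and $\beta=0$;
\item $t=v-1$ and $1/d<\beta<1$, if $d\geq2$;
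\item $t=v-2$ and $\beta=19/20$, if $d\geq5$, $v\geq4$ and $V$ is not a scroll.
\end{enumerate}
Its \emph{exponent} is $\alpha=t+\beta$.

\begin{lemma}\label{fibre}
Let $(t,\beta)$ be a slicing. In general rational coordinates there is a proper closed cone $V'\subset V$ such that
$$\#\{m\in\ZZ^{n-t}:|m|\leq L,\ (c_1,\ldots,c_t,\phi(m))\in V\setminus V'\}\ll L^\beta,$$
uniformly in $L\geq1$, in $c_1,\ldots,c_t\in\ZZ$, and in injective affine maps $\phi:\ZZ^{n-t}\to\ZZ^{n-t}$.
\end{lemma}

\begin{proof}
In case (A) the projection $V\to\AA^t$ is finite. In the other cases its general fibre is the affine part of a general linear section of $\PP(V)$, so it is geometrically irreducible of degree $d$. We put the fibres which are not general into $V'$. Pila~\cite{Pil} shows that an irreducible affine curve of degree $d$ has $O(L^{1/d+\ve})$ integer points of size at most $L$, uniformly in the curve. This proves case (B).

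In case (C) the general fibre is a surface with finitely many lines. Otherwise $\PP(V)$, of dimension $k=v-1$, would contain a family of lines of dimension at least $2k-3$. By a theorem of B.~Segre (see~\cite{Rog}) it would then be linear, a quadric or a scroll. So we may put the lines in the general fibres into $V'$ as well.

It remains to show that an irreducible affine surface of degree $d\geq5$ has $O(L^{19/20})$ integer points of size at most $L$ off its lines, uniformly in the surface. The linear maps to $\AA^3$ which fail to send it finitely and birationally to a surface of degree $d$ lie in a hypersurface of bounded degree. So we can choose a suitable map with bounded integer coefficients. Salberger~\cite[Theorem 7.2]{Sal} shows that, with $O(L^{2/\sqrt d+\ve})$ exceptions, the non-singular integer points of size $O(L)$ on the image lie on $O(L^{1/\sqrt d+\ve})$ curves of degree $O_d(1)$, again uniformly. Pull back these curves and the singular locus, and apply Pila's bound to the components which are not lines. The total is $O(L^{1/2+1/\sqrt5+\ve})$, and $1/2+1/\sqrt5<19/20$.
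\end{proof}

\begin{lemma}\label{table}
There are an admissible exponent $\mu$ and a slicing of exponent $\alpha$ for $V$ such that $3\mu-2\alpha>6$. Moreover, every closed $\QQ$-irreducible cone $Y$ has an admissible exponent $\mu$ with $3\mu-2\dim Y\geq4$.
\end{lemma}

\begin{proof}
Recall that $\dim Z^*\geq7$. The second assertion follows from Lemma~\ref{point} if $\dim Y\leq4$, and from Lemma~\ref{perverse} otherwise.

For the first, let $\Pi$ be the span of $V$, so that $d\geq\dim\Pi-v+1$. If $Z^*\subset V$, then $\dim\Pi=n\geq10$. Lemmas~\ref{point}, \ref{perverse} and~\ref{span} give the following table.
$$
\begin{array}{l|c|c|c}
\text{case}&\mu&\text{slicing}&\alpha\\ \hline
v\leq2&4&\mathrm A&v\\
v=3,\ d=1&5&\mathrm A&3\\
v=3,\ d\geq2&4&\mathrm B&<3\\
4\leq v\leq\dim\Pi\leq6&v+1&\mathrm A&v\\
v=4,\ \dim\Pi=7\text{ or $V$ a scroll}&5&\mathrm A&4\\
v=4,\ \dim\Pi\geq8,\ \text{$V$ not a scroll}&4&\mathrm C&<3\\
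v=5,\ \dim\Pi\geq7&5&\mathrm B&<9/2\\
v=6,\ \dim\Pi\geq7&6&\mathrm B&<6\\
v\geq7,\ Z^*\not\subset V&v&\mathrm A&v\\
v=7,\ Z^*=V&6&\mathrm C&<6\\
v=8,\ Z^*\subset V&7&\mathrm B&<15/2\\
v=9,\ Z^*\subset V&8&\mathrm B&<9\\
v\geq10&v-1&\mathrm A&v
\end{array}
$$
In every row $3\mu-2\alpha>6$. Only the use of (C) for $V=Z^*$ needs comment. The dual of $V$ is then $Z$. A scroll of dimension $7$ has a dual of dimension at most $n-5$, so $V$ is not a scroll. We have $d\geq4$. If $d=4$, then $V$ has minimal degree, so it is a scroll or a cone over the Veronese surface~\cite{EH}. In the latter case its dual would lie in a hyperplane. Hence $d\geq5$.
\end{proof}

\subsection{The main estimate}
Let $P_0$ be a large constant and put $M=\prod_{p\leq P_0}p^{m_p}$ and $\Omega=\prod_{p\leq P_0}\Omega_p$. Define
$$S_q^\Omega(c)=\sumstar_{a\bmod q}\ \EE_{x\bmod qM}1_\Omega(x)e_q(aC(x))e_{qM}(c\cdot x).$$
This is the product of the sums $S_{p^k}(c)$ for $p\nmid M$ and the sums in Lemma~\ref{bad} for $p\mid M$, where $p^k\,\|\,q$. Indeed, by homogeneity each local factor is unchanged when $c$ is multiplied by a unit.

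\begin{proposition}\label{average}
If $P_0$ is large enough, there exists $\eta>0$ such that
$$\sum_{K\leq q<2K}\ \sum_{0\neq c\in\mathcal B\cap\ZZ^n}|S_q^\Omega(c)|\ll B^\ve K^{-\eta}$$
for all $1\leq K\leq B^2$ and all cubes $\mathcal B\subset[-B,B]^n$ of side $K^{1/3}$.
\end{proposition}

\begin{proof}
For each $V$ as in the previous subsection, we will find a proper closed cone $V'\subset V$, independent of $P_0$, such that the estimate holds for the terms with $c\in V\setminus V'$. This suffices. We start with $V=\AA^n$, pass to the components of the closure of $V'(\QQ)$, and continue. Only finitely many cones occur, so $P_0$ can be chosen at the end.

\emph{Step 1: factorising the modulus.} By Lemma~\ref{table}, we can partition $V$ into locally closed cones $U_0,\ldots,U_J$, of dimensions $y_j$, with $S_p(c)\ll p^{-\mu_j/2}$ on $U_j(\FF_p)$. Here $U_0$ is dense, and there is a slicing $(t,\beta)$ of exponent $\alpha$ such that
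\begin{equation}\label{ineq}
3\mu_0-2\alpha>6,\qquad3\mu_j-2y_j\geq4\quad\text{and}\quad y_j<v\qquad(1\leq j\leq J).
\end{equation}
Let $U_{J+1},\ldots,U_{J'}$ be the cones in Lemma~\ref{square}, again of dimensions $y_j$.

Make a general change of coordinates in $\mathrm{SL}_n(\ZZ)$. Then Lemma~\ref{fibre} applies, and the closure of each $U_j$ is finite over the first $y_j$ coordinates. For $1\leq j\leq J$ choose a non-zero integral form $G_j(c_1,\ldots,c_{y_j+1})$ vanishing on $U_j$. It does not vanish on $V$, because $y_j<v$. Enlarge the cone $V'$ of Lemma~\ref{fibre} to contain the zeros of each $G_j$ on $V$.

Given $c\in V(\ZZ)$, write
$$q=q_*\,q_0\cdots q_J\,(q_{J+1}\cdots q_{J'})^2.$$
Here $q_*$ is the product of the $p^k\,\|\,q$ with $p\mid M$ or $k\geq3$. The $q_j$ are square-free and pairwise coprime, and $c\bmod p\in U_j(\FF_p)$ for $p\mid q_j$. We fix $q_*$, $q_0$ and the $q_j$ with $j>J$, and we write $K_j=q_j$ for these $j$. For $1\leq j\leq J$ we only fix a dyadic range $K_j\leq q_j<2K_j$. Put $L_*=q_*^{1/3}$, $L_j=K_j^{1/3}$ for $j\leq J$, and $L_j=K_j^{2/3}$ for $j>J$. Then $c$ lies in a cube of side $O(L_*\prod L_j)$.

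We majorise the local factors at the primes dividing $q_*M$ by cells. Let $\Gamma$ be the intersection of one cell for each such prime, and let $\|\Gamma\|$ be the product of their sizes. Then $\Gamma$ is a coset of a lattice $\Lambda$ whose index is coprime to all the $q_j$. Let $d_i>0$ generate the group $\{c_i:c\in\Lambda,\ c_1=\cdots=c_{i-1}=0\}$. For a cell with parameters $j,s,r$, the $p$-part of $d_i$ is $p^j$ for $r$ indices $i$ and $p^{j+1}$ for the others. Hence
\begin{equation}\label{herm}
\prod_{i=1}^n(1+L_*/d_i)\leq2^n\|\Gamma\|.
\end{equation}

\emph{Step 2: counting.} Put $\tau_0=n$, $\tau_j=y_j+1$ for $1\leq j\leq J$, and $\tau_j=y_j$ for $j>J$. We claim that the number of possible $(c,q_1,\ldots,q_J)$ with $c\in\Gamma\cap(V\setminus V')$ is
\begin{equation}\label{claim}
\ll B^\ve\|\Gamma\|L_0^\alpha\prod_{j\geq1}L_j^{\tau_j}.
\end{equation}
We choose the coordinates of $c$ in order. Once $c_1,\ldots,c_{\tau_j}$ are known, there are $O(B^\ve)$ possibilities for $q_j$, since it is either fixed or a divisor of $G_j(c)\neq0$. By finiteness there are then $O(B^\ve)$ possibilities for all the later coordinates modulo $q_j$. So for $i\leq t$, the number of choices for $c_i$ is
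$$\ll B^\ve\Big(1+\frac{L_*\prod_jL_j}{d_i\prod_{\tau_j<i}q_j}\Big)\ll B^\ve(1+L_*/d_i)\prod_{\tau_j\geq i}L_j.$$

Now put $\tilde q=\prod_{\tau_j\leq t}q_j$ and $L=\prod_{\tau_j>t}L_j$, and let $\Lambda'$ be the part of $\Lambda$ with $c_1=\cdots=c_t=0$. The vector $(c_{t+1},\ldots,c_n)$ lies in one of $O(B^\ve)$ cosets of $\tilde q\Lambda'$, and in a cube of side $O(\tilde qL_*L)$. Let $\lambda_i$ be the successive minima of $\Lambda'$. Using a reduced basis, we cover the points of each coset in the cube by $O(\prod(1+L_*/\lambda_i))$ sets of the form $\{\phi(m):|m|\leq L\}$. Moreover
$$\prod_i(1+L_*/\lambda_i)\ll\#\{c\in\Lambda':|c|\leq L_*\}\ll\prod_{i>t}(1+L_*/d_i).$$
Each of these sets contributes $O(L^\beta)$ points, by Lemma~\ref{fibre}. The remaining $q_j$ are then determined up to $O(B^\ve)$ possibilities. In the product of these estimates, $L_0$ has exponent $t+\beta$, and $L_j$ has exponent at most $\tau_j$ because $\beta<1$. With~\eqref{herm}, this proves~\eqref{claim}.

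\emph{Step 3: summation.} Let $\kappa(q_*)$ be the product of the costs given by Proposition~\ref{cube} and Lemma~\ref{bad}. Then $\sum\kappa(q_*)q_*^\eta$ converges for small $\eta>0$. By~\eqref{ineq}, \eqref{claim} and Lemma~\ref{square}, the sum to be estimated is
$$\ll B^\ve\sum\kappa(q_*)\,q_0^{-(3\mu_0-2\alpha)/6}\prod_{1\leq j\leq J}K_j^{-1/3}\prod_{j>J}q_j^{-4/3}.$$
The sum runs over the parameters fixed in Step 1, subject to $L_*\prod L_j\gg K^{1/3}$. The exponent of $q_0$ is less than $-1$. So for small $\eta$ the sum still converges after we insert the factor $(L_*\prod L_j)^{3\eta}$. It is therefore $O(K^{-\eta})$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{secA}

The real points of $Z$ are Zariski dense. By Lemma~\ref{hess}, there is a non-singular real zero at which eight columns of $H$, say the first eight, are independent. Write $x=(x',x'')$ with $x'\in\RR^8$. On a small ball $\mathcal U$ about this zero we have $\nabla C\neq0$ and
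\begin{equation}\label{lip}
|\nabla C(x',x'')-\nabla C(\tilde x',x'')|\asymp|x'-\tilde x'|.
\end{equation}
Let $w\geq0$ be smooth, positive at the centre, and supported in the concentric ball of half the radius. Put
$$I(t,\xi)=\int w(x)e(tC(x)-\xi\cdot x)\,dx.$$

We use the $\delta$-method in the form given by Marmon and Vishe~\cite[Proposition 1.2]{MV}. For $P\geq1$ and any $A>0$, the indicator function of $m=0$ on $\ZZ$ equals
$$\sum_{q\leq P}\ \sumstar_{a\bmod q}\int_{|z|<(qP)^{-1+\ve}}p_q(z)e((a/q+z)m)\,dz+O_A(P^{-A}).$$
Here $p_q(z)\ll1$, and $p_q(z)=1+O_A((q/P)^A)$ for $|z|\leq P^{-2}$. Take $P=B^{3/2-\ve}$, apply Poisson summation modulo $qM$, and put $t=B^3z$. This gives
$$\frac{N_w(B)}{B^{n-3}}=\sum_{q\leq P}\sum_{c\in\ZZ^n}S_q^\Omega(c)\int_{|t|<B^3(qP)^{-1+\ve}}p_q\Big(\frac t{B^3}\Big)I\Big(t,\frac{Bc}{qM}\Big)dt+o(1).$$

\subsection{The main term}
The series $\mathfrak S=\sum_qS_q^\Omega(0)$ converges absolutely, by Lemmas~\ref{point}, \ref{square} and~\ref{bad} and Proposition~\ref{cube}. Its Euler factors are the $p$-adic densities of zeros, restricted to $\Omega_p$ when $p\mid M$. They are positive by Hensel's lemma, so $\mathfrak S>0$. Since $\nabla C\neq0$ on $\mathcal U$, the function $I(t,0)$ decays rapidly, and its integral $\sigma_\infty$ is the positive real density. By dominated convergence, the terms with $c=0$ tend to $\mathfrak S\sigma_\infty$.

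\subsection{The error term}
Consider the terms with $c\neq0$, $K\leq q<2K$ and $T\leq1+|t|<2T$. Then $KT\ll B^{3/2+\ve}$. Integration by parts shows that the terms with $|c|>KTB^{\ve-1}$ are negligible. So we may assume that $KT\geq B^{1-\ve}$.

Substitute $\tau=qt$, so that $|\tau|\ll KT$ and $dt\leq d\tau/K$. Split $w$ smoothly into pieces of diameter $O(T^{-1/2})$ and integrate by parts on each, as in~\cite[Lemma 9]{BHB}. Up to a negligible error, this gives
$$I\Big(\frac\tau q,\frac{Bc}{qM}\Big)\ll\vol\Big\{x\in\mathcal U:\Big|c-\frac{M\tau}B\nabla C(x)\Big|\leq\frac{KT^{1/2}}{B^{1-\ve}}\Big\}.$$
The right-hand side is independent of $q$.

Fix $\tau$ and $x''$. By~\eqref{lip}, the volume in $x'$ is $O(B^\ve T^{-4})$. From $(KT)^{2/3}\ll B^{1+\ve}$ we get
$$KT^{1/2}/B\ll B^\ve K^{1/3},\qquad|\tau|/B\ll B^\ve K^{1/3}T^{1/3}.$$
So the vectors $c$ for which this volume is non-zero lie in $O(B^\ve T^{8/3})$ cubes of side $K^{1/3}$. Apply Proposition~\ref{average} to each cube, and integrate over $x''$ and $\tau$. The result is
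$$\ll B^\ve\,T\cdot T^{-4}\cdot T^{8/3}K^{-\eta}=B^\ve T^{-1/3}K^{-\eta}\ll B^{\ve-\min(\eta,1/3)}.$$
There are $O(\log^2B)$ dyadic pairs $(K,T)$, so the terms with $c\neq0$ contribute $o(1)$. This completes the proof of Theorem~\ref{thmA}.

\section{Proof of Theorem~\ref{thmB}}\label{secB}

A rational change of variables alters heights by a bounded factor. So it suffices to find $\gg B^{n-3}$ points of height $O(B)$ in any convenient coordinates. In case (I) we take the points with $x_1=x_2=x_3=0$. From now on we assume that $C$ is not of this shape.

\subsection{Forms of shape (II)}
Write $C=\sum_{i=1}^{n-4}w_iQ_i(y)+R(y)$, with $y\in\ZZ^4$ and integral forms. The $Q_i$ are linearly independent. So $Q_1,\ldots,Q_6$ have no common factor, since the multiples of a linear form span only four dimensions. Let $g(y)=\gcd(Q_1(y),\ldots,Q_6(y))$. By Ekedahl's sieve~\cite{Eke}, the upper density of the $y$ with $g(y)>D$ tends to $0$ as $D\to\infty$. So there are $\gg B^4$ primitive vectors $|y|\leq B$ with
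$$y_1>0,\qquad g(y)\ll1,\qquad\max_{i\leq6}|Q_i(y)|\gg B^2.$$
For these, $\Lambda_y=\{w\in\ZZ^6:\sum w_iQ_i(y)=0\}$ is a lattice of rank $5$ and determinant $O(B^2)$.

We discard those $y$ for which $\Lambda_y$ contains a vector with $0<|w|\leq B^{1/4}$. If the form $\sum w_iQ_i$ has rank at least $3$, it has $O(B^{2+\ve})$ primitive zeros $|y|\leq B$, uniformly in $w$~\cite[Theorem 2]{HB02}. This accounts for $O(B^{7/2+\ve})$ vectors $y$. If the rank is at most $2$, then each rational zero satisfies $\ell\cdot y=0$ for some primitive $\ell\in\ZZ^4$ with $|\ell|\ll B^{1/4}$. This accounts for $O(\sum_\ell B^3/|\ell|)=O(B^{15/4})$ vectors $y$.

So $\gg B^4$ vectors remain. For each of them, all the successive minima of $\Lambda_y$ are $O(B)$, by Minkowski's second theorem. Choose $w_7,\ldots,w_{n-4}$ to be multiples of $g=g(y)$ in $[-B,B]$. The solutions $(w_1,\ldots,w_6)$ of
$$\sum_{i=1}^{n-4}w_iQ_i(y)+gR(y)=0$$
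form a coset of $\Lambda_y$, in a hyperplane at distance $O(B)$ from the origin. Hence $\gg B^3$ of them have size $O(B)$. The points $(w:gy)$ are distinct and lie on $X$, and their number is $\gg B^4\cdot B^{n-10}\cdot B^3=B^{n-3}$.

\subsection{Forms of shape (III)}
Put $m=n-5$. We single out four variables $w_1,\ldots,w_4$ which occur only in the quadratic form, and complete the square in them. This gives
$$C=z\Big(Q_0(w_1,\ldots,w_r)+\sum_{r<i\leq4}w_i\ell_i(y,z)+Q_1(y,z)\Big)+R(y),\qquad y=(y_1,\ldots,y_m).$$
Here $Q_0$ is non-singular of rank $r$, and the linear forms $\ell_i$ are independent. Since (I) is excluded, $R$ is irreducible over $\QQ$. A substitution $y\mapsto Ay+zb$ preserves this shape. So we may assume that $\ell_4\in\{y_2,z\}$ if $r\leq3$, and also that $\ell_3=y_1$ if $r\leq2$. We may take all the forms to be integral. We will choose $(y,z)$ with $z\mid R(y)$, and then solve
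\begin{equation}\label{fib}
Q_0(w_1,\ldots,w_r)+\sum_{r<i\leq4}w_i\ell_i(y,z)=F,\qquad F=-R(y)/z-Q_1(y,z).
\end{equation}

Let $P_0$ be a large constant, exceeding the prime factors of $2\det Q_0$. Let $\omega\geq0$ be a smooth bump function near a point at which $y_1y_2R(y)\neq0$. If $r=4$, we choose this point so that $-R(y)$ is a real value of $Q_0$. Let $\delta>0$ be a small constant. If $\omega(y/B)\neq0$ and $\delta B\leq z\leq2\delta B$, then $|y_1|\asymp|y_2|\asymp B$ and $|F|\asymp B^2$, and $F$ has the sign of $-R(y)$.

\begin{lemma}\label{pairs}
There is a constant $D$ such that $\gg B^m$ integer pairs $(y,z)$ in this region satisfy $z\mid R(y)$, $\gcd(y_1,z)=1$, $\gcd(y_1,y_2)\leq D$,
$$\sum_{p\mid zy_2F}\frac1p\leq D,\qquad\text{and}\qquad p^D\nmid y_2F\quad\text{for all }p\leq P_0.$$
\end{lemma}

\begin{proof}
Let $\mathcal S_p=\{y\in\FF_p^m:R(y)=0,\ y_1\neq0\}$. Either $R$ is absolutely irreducible, and we put $k=\QQ$, or it has a linear factor over a cubic field $k$. Let $\nu_p$ be the number of primes of degree one of $k$ above $p$. Then
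$$\rho(p):=p^{1-m}\#\mathcal S_p=\nu_p+O(p^{-1/2}).$$
We restrict $z$ to square-free products of primes $p>P_0$ with $\nu_p>0$, and extend $\rho$ and $\mathcal S_p$ multiplicatively. The series $\sum\rho(z)z^{-s}$ is $\zeta_k(s)$ times an Euler product which converges absolutely for $\Re s>1/2$. So $\sum_{z\leq x}\rho(z)$ is asymptotic to a positive multiple of $x$.

Let $c\neq0$ be an integer vector. The set $\mathcal S_p$ is stable under scaling, so the average of $e_p(c\cdot y)$ over $\mathcal S_p$ is $O(1/p)$, unless $p\mid c$ or $R$ vanishes identically on $c^\perp$ modulo $p$. As $R$ has no rational linear factor, there is an integer vector $y\perp c$ with $|y|\ll|c|$ and $R(y)\neq0$. So the product of the exceptional primes is $O(|c|^4)$. The average of $e_z(c\cdot y)$ over $\mathcal S_z$ is therefore $O(|c|^4z^{\ve-1})$. For $d$ coprime to $z$ and any $b$, Poisson summation now gives
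\begin{equation}\label{equi}
\sum_{\substack{y\equiv b\bmod d\\ y\bmod z\in\mathcal S_z}}\omega(y/B)=\frac{B^m\rho(z)}{d^mz}\Big(\int\omega+O(d^{m+4}B^{\ve-1})\Big).
\end{equation}
We use this for $d\leq B^\theta$, where $\theta=1/(2m+8)$.

Give the pairs $(y,z)$ with $y\bmod z\in\mathcal S_z$ the weight $\omega(y/B)$. The total weight is $\asymp B^m$, and we normalise it to a probability measure. A prime $p$ divides $z$ with probability $O(1/p)$. For fixed $z$, the polynomial $zy_2F$ in $y$ has the fixed leading form $-y_2R(y)$. So~\eqref{equi} shows that a prime $p\leq B^\theta$ divides $zy_2F$ with probability $O(1/p)$. There are $O(1)$ larger prime factors, so $\sum_{p\mid zy_2F}1/p$ has bounded mean. Similarly, for $p\leq P_0$ the probability that $p^D\mid y_2F$ is small when $D$ is large.

Finally, let $d=\gcd(y_1,y_2)$, which is coprime to $z$. By~\eqref{equi}, the probability that $D<d\leq B^\theta$ is $O(1/D)$. There are $O(B^{m-\theta})$ vectors $y$ with $d>B^\theta$, and each occurs with $O(B^\ve)$ values of $z\mid R(y)$. So all the conditions hold with probability at least $1/2$, once $D$ and $B$ are large.
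\end{proof}

We show that for each of these pairs, the equation~\eqref{fib} has $\gg B^2$ rational solutions $w$ of size $O(B)$ with bounded denominator.

If $r\leq2$, choose integers $w_1,w_2\in[-B,B]$ freely. The coefficients of $w_3$ and $w_4$ have size $\asymp B$ and bounded greatest common divisor. So we can solve for these two variables.

If $r=3$, let $l$ be the largest divisor of $\ell_4$ with no prime factor $p\leq P_0$. Then $l\asymp B$ and $|\ell_4|/l\ll1$. For $p\mid l$, the congruence $Q_0\equiv F\bmod p$ has at least $p^2-p$ non-singular solutions. So $Q_0\equiv F\bmod l$ has at least $l^2\prod_{p\mid l}(1-1/p)\gg B^2$ solutions in $[1,l]^3$. Each determines a suitable $w_4$.

If $r=4$, then $Q_0$ represents every non-zero element of $\QQ_p$. For $p\leq P_0$, the integer $F$ lies in one of finitely many classes modulo squares of $p$-adic units. So there is a fixed integer $D'$, composed of such primes, for which the equation $Q_0(w)=D'^2F$ has $p$-adic density $\gg1$ for all $p\leq P_0$. For larger $p$, the density is at least $1-p^{-2}$ if $p\nmid F$, and at least $1-p^{-1}$ if $p\mid F$. So the singular series $\mathfrak S$ is $\gg1$. Kloosterman's asymptotic formula, in the form~\cite[Theorem 4]{HB96}, states that a smoothly weighted count of the solutions of size $O(B)$ equals $\sigma_\infty\mathfrak SD'^2|F|+O(|F|^{3/4+\ve})$. Here $\sigma_\infty>0$, by our choice of the sign of $F$. So there are $\gg B^2$ solutions.

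The pairs $(y,z)$ are primitive and have $z>0$, so the resulting points $(w:y:z)\in X(\QQ)$ are distinct. They have height $O(B)$, and their number is $\gg B^{m+2}=B^{n-3}$. This proves Theorem~\ref{thmB}, and with it Theorem~\ref{main}.

\end{document}
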